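# Impartial selection with subpolynomial additive loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** A group selects one of its $n$ members from their nominations of one another, and no member may influence its own selection. The loss is the difference between the maximum number of nominations and the number received by the winner. All previous worst-case bounds on the loss were polynomial in $n$. For one nomination per member, we improve the deterministic bound from $O(\sqrt n)$ to $2^{O(\sqrt{\log n})}$, and the randomized bound from $O(\sqrt n)$ to the constant $6$. For arbitrarily many nominations, we improve the randomized bound from $O(n^{2/3}\log^{1/3}n)$ to $O(\log n)$. In that model we also show that constant loss is impossible, both for randomized mechanisms and for mechanisms selecting a bounded number of winners.

## 1. Introduction

Let $\mathcal G_n(d)$ be the set of loopless directed graphs on $V=\{1,\dots,n\}$ with outdegrees at most $d$, where $1\le d\le n-1$. The case $d=1$ is called *plurality*, and $\mathcal G_n=\mathcal G_n(n-1)$ is called *approval*. Write $x_v$ for the indegree of $v$ and $\Delta=\max_v x_v$. Let $G_{-v}$ be $G$ with the outgoing edges of $v$ deleted.

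A *mechanism* assigns to each graph selection probabilities $p_v(G)\ge0$ with $\sum_v p_v(G)\le1$. It is *deterministic* if these all lie in $\{0,1\}$, and *impartial* if $p_v(G)$ depends only on $G_{-v}$. Its *loss* is the maximum over $G$ of
$$\Delta-\sum_v p_v(G)\,x_v .$$

### Previous results

Impartial selection was introduced by Alon, Fischer, Procaccia and Tennenholtz [1] and by Holzman and Moulin [5]. To our knowledge, the best bounds on the loss are the following.

- Caragiannis, Christodoulou and Protopapas [2] gave randomized mechanisms with loss $O(\sqrt n)$ for plurality and $O(n^{2/3}\log^{1/3}n)$ for approval. They showed that $\sqrt n$ is optimal within a class of sampling mechanisms.
- Cembrano, Fischer, Hannon and Klimm [3] gave a deterministic mechanism with loss $O(\sqrt{nd})$. They also proved that deterministic mechanisms for approval have loss $n-1$.
- Cembrano, Fischer and Klimm [4], extending Tamura and Ohseto [7], studied deterministic *correspondences*, which select up to $k\ge2$ vertices. For approval they guarantee that every selected vertex is within $\lfloor (n-2)/(k-1)\rfloor+1$ of $\Delta$. Their lower bound is $1$, and they ask for the optimal trade-off.

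For general randomized mechanisms, no lower bound growing with $n$ was known.

### New results

The mechanisms in Theorems 1–3 always select exactly one vertex.

**Theorem 1.** There is a deterministic impartial mechanism on $\mathcal G_n(d)$ with loss
$$2^{O\left(\sqrt{\log n\,\cdot\,\log 2d}\right)},$$
where the implied constant is absolute. In particular, the loss is $n^{o(1)}$ whenever $d=n^{o(1)}$.

**Theorem 2.** There is a randomized impartial mechanism on $\mathcal G_n(1)$ with loss less than $6$. Its probabilities are computable in polynomial time.

**Theorem 3.** There is a randomized impartial mechanism on $\mathcal G_n$ with loss $O(\log n)$.

**Theorem 4.** Let $h,k\ge1$ be integers and let $n\ge(8k)^{(h+1)!}$. Let $p:\mathcal G_n\to[0,1]^V$ be impartial, with $\sum_v p_v(G)\le k$ for all $G$. Then some $G\in\mathcal G_n$ has $\Delta\ge h$ and
$$\sum_{v:\,x_v>\Delta-h}p_v(G)<\tfrac12 .$$

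With $k=1$, Theorem 4 gives loss at least $h/2$. So every randomized impartial mechanism for approval has loss $\Omega(\log\log n/\log\log\log n)$. For a deterministic correspondence, the displayed sum must be zero. Hence a constant guarantee in the setting of [4] requires $k\ge n^{\Omega(1)}$.

Theorem 2 is optimal up to the constant. If the only edges form a 2-cycle, one of its vertices has probability at most $1/2$. Deleting that vertex's outgoing edge gives loss at least $1/2$ [1].

For randomized mechanisms we use the standard definition of impartiality given above, as in [2]. We do not claim that ours are lotteries over deterministic impartial mechanisms, and we make no running-time claim for Theorems 1 and 3. The four proofs are independent, and notation is local to each section.

## 2. The deterministic mechanism

Put
$$j=1+\Big\lceil\sqrt{\log n/\log 2d}\,\Big\rceil,\qquad t=(2^{21}d)^j .$$
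We construct a mechanism with loss at most $jt+2j+1$. Since $\log 2d\le2\log n$, this proves Theorem 1.

### 2.1 Idea

As in [3], we ignore the votes of possible winners. We do this in stages $0,\dots,j$. At stage $0$ all votes are hidden, and each stage reveals most of the votes that are still hidden. A vertex stays hidden if it receives many votes that are revealed later, or if it might be the best candidate of the current stage.

This description is circular, since later stages determine who is hidden in earlier ones. We turn it into a system of equations with a *unique* solution. The winner's votes play no part in that solution, so uniqueness gives impartiality.

The difficulty is that "best candidate" is discontinuous. We handle it with *alerts*, which flag the candidates whose scores may vary. All alerted candidates stay hidden, as does the best unalerted one. A vertex's $d$ votes are faded out one at a time, so alerts travel along paths without branching. This keeps the number of alerted candidates small.

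### 2.2 The equations

Give the edges leaving each vertex distinct labels $c(e)\in\{1,\dots,d\}$, in the order of their heads. The lemmas below hold for any such distinct labels.

Write $[r]=\min\{1,\max\{0,r\}\}$. For $m=1,2,3$ and $c=1,\dots,d$, define
$$\rho_m(r)=[8r-3-m],\qquad \omega_c(h)=\big[2(c-h)-\tfrac12\big],$$
$$\tau_c(h)=\max\{0,\min\{h-c+1,\;c-h\}\}.$$
We use the following properties.

- The functions $\rho_1,\rho_2,\rho_3$ rise from $0$ to $1$ on the intervals $[\frac48,\frac58]$, $[\frac58,\frac68]$, $[\frac68,\frac78]$ respectively.
- We have $\omega_c(0)=1$, and $\omega_c(h)=0$ for $h\ge d$.
- The function $\tau_c$ is positive exactly on $(c-1,c)$.
- If $\tau_c(h)\le\frac14$, then $\omega_c(h)\in\{0,1\}$.

The unknowns are $z=(z^1,\dots,z^j)$ and $s=(s^0,\dots,s^{j-1})$, with each $z^i,s^i\in[0,1]^V$. Given $(G,z,s)$, we define *hiding levels* $h^i\in[0,d+1]^V$ recursively, starting from $h^0_v=d+1$.

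For $0\le i\le j$, an edge $e=(v,u)$ has *weight* $\omega_{c(e)}(h^i_v)$ at stage $i$. The *score* $y^i_u$ is the total weight of the edges entering $u$. For $0\le i<j$, put
$$g^i_e=\max_{0\le k\le i}2^{\,i-k+2}\,\tau_{c(e)}(h^k_v)\qquad\text{for } e=(v,u),$$
$$b^i_v=\max\Big(\{2^iz^k_v:k>i\}\cup\{2^{\,i-k}s^k_v:k<i\}\Big).$$
The *alert* at $u$ is
$$A^i_u=\max\ \min\{b^i_v,\,g^i_{e_1},\dots,g^i_{e_r}\},$$
where the maximum is over all vertices $v$ and all directed paths $e_1,\dots,e_r$ from $v$ to $u$. The empty path is allowed, so $A^i_u\ge b^i_u$. Finally, set
$$h^{i+1}_u=(d+1)\min\Big\{[h^i_u-d],\ \rho_1\big(\max\{A^i_u,s^i_u\}\big)\Big\}.\tag{1}$$

The *candidates* of stage $i$ are $C^i=\{u:h^i_u=d+1\}$. For candidates $u,v$, write $v\succ_i u$ if $(y^i_v,v)>(y^i_u,u)$ lexicographically. Define
$$Z^i_u=\min\{1,\ (y^i_u-y^{i-1}_u)/t\}\qquad(1\le i\le j),$$
$$S^i_u=\min\Big(\{1-\rho_2(A^i_u)\}\cup\{\rho_3(A^i_v):v\in C^i,\ v\succ_i u\}\Big)\qquad(0\le i<j,\ u\in C^i),$$
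and put $S^i_u=0$ for $u\notin C^i$.

**The mechanism.** Take the unique solution of
$$z=Z(z,s),\qquad s=S(z,s),\tag{2}$$
and select the $\succ_j$-largest element of $C^j$.

We show below that the solution exists, that it is unique, and that $C^j\ne\emptyset$.

**Lemma 5.** For every $(z,s)$:

(a) If $h^{i+1}_v>0$, then $h^k_v>d$ for all $k\le i$.

(b) Edge weights are nondecreasing in $i$. In particular, $Z^i\in[0,1]^V$.

(c) For each $v$ and $i$, at most one of the numbers $[h^i_v-d]$ and $g^i_e$, for $e$ leaving $v$, is positive.

(d) Each $S^i$ has at most one nonzero coordinate.

*Proof.* Part (a) follows by applying (1) repeatedly.

For (b), either $h^i_v>d$, and the edges leaving $v$ have weight $0$ at stage $i$; or $h^{i+1}_v=0$, and they have weight $1$ at stage $i+1$.

For (c), part (a) shows that at most one $k$ has $h^k_v\in(0,d)$, and that no $k\le i$ does if $h^i_v>d$. The functions $\tau_c$ are positive on disjoint subintervals of $(0,d)$.

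For (d), suppose $v\succ_i u$ and $S^i_u>0$. Then $A^i_v>6/8$, so $S^i_v=0$. ∎

Part (c) has the following consequence.

> **No branching.** From any vertex, at most one vertex $u$ with $[h^i_u-d]>0$ is reachable along edges with $g^i_e>0$.

Indeed, a walk along such edges has at most one way to continue at each step, and it stops at any such $u$.

### 2.3 Existence and uniqueness

Fix $G$. For two choices of $(z,s)$, let $\delta$ denote the difference between corresponding quantities, and let $\|\cdot\|$ be the $\ell_1$ norm. Put
$$\Lambda=74d,\qquad \zeta=\sum_k\|\delta z^k\|,\qquad \sigma_k=\|\delta s^k\|,$$
$$\|\delta s\|_*=\sum_k(64\Lambda)^{-k}\sigma_k,\qquad R_i=\Lambda^i\zeta+\sum_{k<i}\Lambda^{i-k}\sigma_k .$$

**Lemma 6.** We have $\|\delta A^i\|_\infty\le R_i$ for $i<j$, and
$$\frac1t\sum_{i=1}^j\big(\|\delta y^i\|+\|\delta y^{i-1}\|\big)\le\frac{\zeta+\|\delta s\|_*}{128}.\tag{3}$$

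*Proof.* Let $H_i=\|\delta h^i\|$ and
$$X_i=2^i\zeta+\sum_{k<i}2^{i-k}\sigma_k+\sum_{k\le i}2^{i-k+2}H_k .$$
Since $\sum_c|\tau_c(h)-\tau_c(h')|\le|h-h'|$, we have
$$\|\delta A^i\|_\infty\le\|\delta b^i\|+\|\delta g^i\|\le X_i .$$
Since $\sum_c|\omega_c(h)-\omega_c(h')|\le2|h-h'|$, we also have $\|\delta y^i\|\le2H_i\le X_i/2$.

Regard $h^{i+1}/(d+1)$ as a function of the nonnegative input vector $(b^i,g^i,s^i,\kappa)$, where $\kappa_v=[h^i_v-d]$. Move between the two inputs one coordinate at a time, first down to their coordinatewise minimum and then up. The total distance travelled is their $\ell_1$ distance. Every intermediate input has property (c), and hence has no branching.

An output coordinate $u$ is zero unless $\kappa_u>0$. By no branching, changing one coordinate of $b^i$ or $g^i$ therefore affects at most one output coordinate. The same is clear for $s^i$ and $\kappa$. The Lipschitz constant is $8$ for $b^i,g^i,s^i$, and $1$ for $\kappa$. Thus
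$$H_{i+1}\le(d+1)(8X_i+8\sigma_i+H_i)\le18d\,(X_i+\sigma_i),$$
and so
$$X_{i+1}=2X_i+2\sigma_i+4H_{i+1}\le\Lambda(X_i+\sigma_i).$$
As $X_0=\zeta$, we get $X_i\le R_i$. The left side of (3) is then at most
$$\frac1t\sum_{i=0}^jR_i\le\frac{2R_j}{t}\le\frac{2(64\Lambda)^j}{t}\big(\zeta+\|\delta s\|_*\big).$$
Since $64\Lambda\le2^{13}d$, we have $t\ge256(64\Lambda)^j$, which proves (3). ∎

By (3), the map $z\mapsto Z(z,s)$ is a contraction for each $s$. Let $z(s)$ be its unique fixed point. For two such fixed points, (3) gives
$$\zeta\le\|\delta s\|_*/127.\tag{4}$$
For the rest of this subsection, evaluate everything at $(z(s),s)$. Then $h,y,g,b,A$ are continuous functions of $s$. Neighbourhoods are taken relative to the cube in which $s$ lies.

**Lemma 7.** If $A^i_u<1$ at $s=\bar s$, then $h^i_u$ and $y^i_u$ are constant on a neighbourhood of $\bar s$.

*Proof.* Let $U$ be the set of vertices, including $u$, from which $u$ is reachable along edges with $g^i_e\ge1$ at $\bar s$. Call an edge *entering* if its head is in $U$ and its tail is not. At $\bar s$,
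$$b^i_v<1\quad(v\in U),\qquad g^i_e<1\quad(e\text{ entering}).$$
These inequalities persist on a convex neighbourhood $\mathcal N$ of $\bar s$. Throughout $\mathcal N$ they imply the following.

1. For an entering edge $e$ with tail $v$ and for $k\le i$, we have $\tau_{c(e)}(h^k_v)<1/4$. Its stage-$k$ weight is therefore $0$ or $1$, and by continuity is constant on $\mathcal N$.
2. For an entering edge $e$ and $k<i$, we have $g^k_e<1/2$.
3. For $v\in U$ and $k<i$, we have $s^k_v<1/2$. Also, every term in the definition of $b^k_v$ is below $1/2$, except possibly the terms $2^kz^m_v$ with $k<m\le i$.

Let $\hat G$ keep only the edges with both ends in $U$, with their labels. Let $\hat z^m_v=z^m_v$ for $v\in U$ and $m\le i$, and let all other coordinates of $\hat z$ be zero. Use hats for quantities computed from $(\hat G,\hat z,0)$.

We claim that $h^k=\hat h^k$ on $U$ for all $k\le i$. This holds for $k=0$. Suppose it holds up to some $k<i$. Then $g^k=\hat g^k$ on the edges of $\hat G$, so facts 2 and 3 give
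$$\max\{A^k_v,\ s^k_v,\ \tfrac12\}=\max\{\hat A^k_v,\ \tfrac12\}\qquad(v\in U).$$
Since $\rho_1$ vanishes up to $1/2$, equation (1) proves the claim for $k+1$.

By fact 1 and the claim, $y^k_v-\hat y^k_v$ is constant on $\mathcal N$ for $v\in U$ and $k\le i$. Compare two points of $\mathcal N$. The equation $z=Z(z,s)$ on $U$, followed by (3) for $\hat G$, gives
$$\sum_k\|\delta\hat z^k\|\le\frac1t\sum_{k=1}^i\big(\|\delta\hat y^k\|+\|\delta\hat y^{k-1}\|\big)\le\frac1{128}\sum_k\|\delta\hat z^k\|.$$
So $\hat z$ is constant on $\mathcal N$, and hence so are $h^i_u$ and $y^i_u$. ∎

**Lemma 8.** The system (2) has exactly one solution.

*Proof.* It suffices to show that $s\mapsto S(z(s),s)$ is a contraction in $\|\cdot\|_*$.

Fix $\bar s$ and $i$. A vertex with $A^i_u\ge1$ at $\bar s$ has $\rho_2(A^i_u)=\rho_3(A^i_u)=1$ near $\bar s$. Whether or not it is a candidate, it has $S^i_u=0$ there and does not affect any other coordinate of $S^i$. By Lemma 7, every other vertex has constant score and constant candidate status near $\bar s$.

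So near $\bar s$, each $S^i_u$ is either identically zero or the minimum of a fixed family of $8$-Lipschitz functions of coordinates of $A^i$. For any two points near $\bar s$, Lemmas 5(d) and 6 give
$$\|\delta S^i\|\le2\|\delta S^i\|_\infty\le16R_i .$$
Summing over $i$ and using (4),
$$\|\delta S\|_*\le16\sum_i(64\Lambda)^{-i}R_i\le16\Big(\frac{64}{63}\,\zeta+\frac1{63}\|\delta s\|_*\Big)\le\frac12\|\delta s\|_* .$$
This holds near every point of the cube. Subdividing segments shows that it holds globally, and Banach's fixed point theorem applies. ∎

### 2.4 Loss and impartiality

From now on $(z,s)$ is the solution of (2).

**The best candidate survives.** Let $u$ be the $\succ_i$-largest element of $C^i$, where $i<j$. Either $A^i_u\ge5/8$, or $s^i_u=S^i_u=1$. In both cases (1) gives $u\in C^{i+1}$. Since $C^0=V$, every $C^i$ is nonempty, and the mechanism is well defined. By Lemma 5(b), the numbers $M_i=\max_{u\in C^i}y^i_u$ are nondecreasing in $i$.

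**Few votes stay hidden.** Let $N_i=|\{v:h^i_v>0\}|$. All but at most $dN_i$ edges have weight $1$ at stage $i$, so
$$\sum_{k>i}\|z^k\|\le\frac1t\sum_u(y^j_u-y^i_u)\le\frac{dN_i}{t}.$$
By Lemma 5(d), at most $2^{i+1}dN_i/t+i$ vertices have $b^i_v>1/2$.

If $h^{i+1}_u>0$, then $h^i_u>d$. Moreover, either $s^i_u>0$, or $u$ is reachable along edges with $g^i_e>0$ from a vertex with $b^i_v>1/2$. By no branching,
$$N_{i+1}\le\frac{2^{i+1}d}{t}N_i+i+1\le(2d)^{1-j}N_i+j .$$
Our choice of $j$ gives $j\ge2$ and $(2d)^{j(j-1)}\ge n$. Hence $N_j\le2j+1$.

**Loss.** Let $u$ have indegree $\Delta$. Let $i$ be the largest index with $z^i_u=1$, or let $i=0$ if there is none. For $k<i$ we have $A^k_u\ge b^k_u\ge1$, so (1) gives $u\in C^i$. For $k>i$ we have $y^k_u-y^{k-1}_u<t$. Also $y^j_u\ge\Delta-N_j$. The winner $w$ therefore satisfies
$$x_w\ge M_j\ge M_i\ge y^i_u\ge\Delta-jt-2j-1 .$$

**Impartiality.** Suppose $w$ wins in $G$, and let $G'_{-w}=G_{-w}$. By Lemma 5(a), $h^i_w>d$ for every $i$. At these hiding levels any edge leaving $w$, whatever its head and label, has weight $0$ and $g^i_e=0$.

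Evaluate the recursion on $G'$ with the same $(z,s)$. By induction on $i$, the vectors $h^i,y^i,A^i$ are the same as for $G$. Thus $(z,s)$ solves (2) for $G'$. By Lemma 8 it is the solution used by the mechanism, so $w$ wins in $G'$. Exchanging $G$ and $G'$ gives the converse. This proves Theorem 1. ∎

## 3. Constant loss for plurality

We start from a noisy version of the rule "select $w$ if it has the largest indegree in $G_{-w}$" from [4, 7]. We then add alternating corrections along paths so that the probabilities sum to exactly one.

### 3.1 Definition

Let
$$F(r)=\min\{1,2^r\},\qquad D(r)=F(r+1)-F(r)=\min\{F(r),1-F(r)\}.$$
Derivatives are taken almost everywhere. Note that $|D'|=F'$.

For $H\in\mathcal G_n(1)$, define functions of $\lambda\in\mathbb R$ by $F_u=F(\lambda-x_u(H))$ and $D_u=D(\lambda-x_u(H))$. The directed cycles $C$ of $H$ are vertex-disjoint. Put
$$K_C=\prod_{u\in C}F_u-\prod_{u\in C}(-D_u),\qquad K^H=\prod_CK_C\prod_{u\text{ on no cycle}}F_u .$$
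Since $0\le D\le F$ and $|D'|\le F'$, every $K_C$ is nonnegative and nondecreasing. The function $K^H$ tends to $0$ at $-\infty$ and to $1$ at $+\infty$. Moreover,
$$K^H\le\Big(\prod_uF_u\Big)^{2/3}.\tag{5}$$
To see this, note that $K_C\le\prod_{u\in C}F_u$ for an even cycle. An odd cycle has length at least $3$, so Hölder's inequality gives $K_C\le\prod_{u\in C}(F_u^3+D_u^3)^{1/3}$. Finally, $F^3+D^3\le F^3+F^2(1-F)=F^2$.

Suppose $v=v_0\to\dots\to v_r=w$ is a path in $G_{-w}$, with $r\ge0$. It is unique, and none of its vertices lies on a cycle of $G_{-w}$. Define
$$I(v,w)=(-1)^r\,K^{G_{-w}}\,\frac{F'_{v_0}}{F_{v_0}}\prod_{i=1}^r\frac{D_{v_i}}{F_{v_i}},$$
with all quantities computed in $G_{-w}$. If there is no such path, put $I(v,w)=0$. The mechanism is
$$p_w(G)=\sum_v\int_{-\infty}^{\infty}I(v,w)\,d\lambda .$$

It is impartial by construction. The integrands vanish for $\lambda>n$. On $(-\infty,0)$ and between consecutive integers, each is $\ln2$ times a polynomial in $2^\lambda$ without constant term. These polynomials have degree at most $n$ and rational coefficients of polynomial size. So $p$ can be computed exactly in polynomial time.

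### 3.2 The probabilities sum to one

Fix $v$. We claim that $\sum_wI(v,w)$ is the part of $(K^G)'$ that comes, in the product rule, from differentiating $F_v$ and $D_v$. Summing over $v$ and integrating then gives $\sum_wp_w=1$.

Let $v=v_0\to\dots\to v_R$ be the maximal simple path from $v$ in $G$, and let $I_r=I(v,v_r)$. The factors belonging to vertices off this path are common to all terms, and we omit them. Write $F_i,D_i$ for the functions of $v_i$ computed in $G$. A superscript $+$ means that the indegree has been lowered by one, so $F_i^+=F_i+D_i$. Put
$$T_r=F_0'\,D_1\cdots D_r\,F_{r+1}\cdots F_R .$$

*Case 1: $v_R$ has no outgoing edge.* For $r<R$, deleting the edge of $v_r$ replaces $F_{r+1}$ by $F_{r+1}^+$, so $I_r=(-1)^r(T_r+T_{r+1})$. Also $I_R=(-1)^RT_R$. The sum telescopes to $T_0$, as claimed.

*Case 2: $v_R\to v_0$.* The terms with $r<R$ are as in Case 1, while
$$I_R=(-1)^R(F_0'+D_0')D_1\cdots D_R .$$
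The sum is $T_0+(-1)^RD_0'D_1\cdots D_R$, which is the required part of the derivative of the cycle factor.

*Case 3: $v_R\to v_k$, with $1\le k<R$.* Put
$$P=(-1)^{k-1}F_0'D_1\cdots D_{k-1},\quad \Phi=F_{k+1}\cdots F_R,\quad \Psi=(-1)^{R-k}D_{k+1}\cdots D_R .$$
The cycle $C=\{v_k,\dots,v_R\}$ has $K_C=F_k\Phi+D_k\Psi$, and
$$I_{k-1}=P(F_k^+\Phi+D_k^+\Psi),\qquad \sum_{r=k}^{R-1}I_r=PD_k(\Psi-\Phi),\qquad I_R=-PD_k^+\Psi .$$
These add up to $PK_C$. Each term with $r<k-1$ contains the unchanged factor $K_C$. The total is therefore $K_C$ times the sum in Case 1 for the path $v_0,\dots,v_{k-1}$. It equals $F_0'F_1\cdots F_{k-1}K_C$, as claimed.

### 3.3 Nonnegativity and loss

Fix $w$ and compute in $G_{-w}$. Write $K^{G_{-w}}=F_wBE$, where $B$ is the product of $F_v$ over the vertices $v\ne w$ that have a path to $w$. Both $B$ and $E$ are nonnegative and nondecreasing. Let
$$m_w=\int I(w,w)=\int F_w'BE .$$
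Using $D_w\le1-F_w$, and $D\le F$ at the interior vertices of each path, we get
$$\sum_{v\ne w}|I(v,w)|\le(1-F_w)B'E\le(1-F_w)(BE)' .$$
By integration by parts, the right side has integral $m_w$. Hence
$$0\le p_w\le2m_w .$$

Now let $\Pi=\prod_uF_u$, computed in $G$. Deleting the edge of $w$ leaves $F_w$ unchanged and at most doubles this product. So (5) gives
$$m_w\le\int\frac{F_w'}{F_w}\,(2\Pi)^{2/3}.$$
We have $F_w'=0$ for $\lambda>x_w$, and $\Pi(\Delta-k)\le2^{-k}$. Thus, for every integer $k\ge1$,
$$\sum_{w:\,x_w\le\Delta-k}p_w\le2^{5/3}\int_{-\infty}^{\Delta-k}\Pi'\,\Pi^{-1/3}\,d\lambda\le3\cdot2^{-2(k-1)/3}.$$
The loss is at most $3+\sum_{k\ge4}3\cdot2^{-2(k-1)/3}<6$. This proves Theorem 2. ∎

## 4. Logarithmic loss for approval

### 4.1 A determinant identity

For each nonempty $S\subseteq V$, let $Q^S$ be a probability vector on $V$. For a sequence $\mathbf v=(v_1,\dots,v_m)$ of distinct vertices, put
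$$S_i=\{v_1,\dots,v_i\},\qquad \mathcal D(\mathbf v)=\det\big(Q^{S_i}_{v_a}\big)_{a,i=1}^m .$$
Define
$$p_w=\sum_{m=1}^n(-1)^{m-1}\sum_{\substack{\mathbf v\text{ of length }m\\ v_1=w}}\mathcal D(\mathbf v).\tag{6}$$
Only sets containing $w$ occur in $p_w$. So if each $Q^S$ is independent of the edges leaving $S$, then $p_w$ depends only on $G_{-w}$.

The next proof uses the cancellation familiar from algebraic proofs of Sperner's lemma.

**Lemma 9.** $\sum_wp_w=1$.

*Proof.* Let $S_0=\emptyset$ and choose any probability vector $Q^\emptyset$. Let $T_m$ be the sum of $\mathcal D(\mathbf v)$ over all sequences of length $m$.

For each such sequence, form the $(m+1)\times(m+1)$ matrix whose column $i$, for $0\le i\le m$, is
$$(1,Q^{S_i}_{v_1},\dots,Q^{S_i}_{v_m})^{\mathsf T}.$$
Let $J_m$ be the sum of the determinants of these matrices. Then $J_0=1$. Also $J_n=0$, because for $m=n$ the first row is the sum of the others.

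For $m\ge1$, expand along the first row and sum over sequences.

- Column $0$ contributes $T_m$.
- A column $i$ with $0<i<m$ contributes zero. Exchanging $v_i$ and $v_{i+1}$ preserves all sets other than $S_i$, and exchanges two rows of the minor.
- In the minor for column $m$, the vertex $v_m$ occurs only as the index of the last row. We may sum over all $v_m\in V$, since a repeated vertex gives two equal rows. The last row becomes all ones. Moving it to the top shows that the contribution is $(-1)^m(-1)^{m-1}J_{m-1}=-J_{m-1}$.

Hence $T_m=J_m+J_{m-1}$, and $\sum_{m=1}^n(-1)^{m-1}T_m$ telescopes to $1$. ∎

### 4.2 Choosing the distributions

It remains to choose $Q^S$ so that the first term of (6) dominates. We use the exponential mechanism of McSherry and Talwar [6] at several scales. For $\beta>0$ and $y\in\mathbb R^V$, let
$$q^\beta_u(y)=\frac{e^{\beta y_u}}{\sum_ve^{\beta y_v}} .$$
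We have $-\ln q^\beta_u(y)\ge\beta(\max_vy_v-y_u)$, and the entropy of $q^\beta(y)$ is at most $\ln n$. Therefore
$$\sum_uq^\beta_u(y)\,(\max_vy_v-y_u)\le\frac{\ln n}{\beta}.\tag{7}$$

Fix an absolute constant $0<\varepsilon\le1/4$, to be chosen below. For $\ell\ge0$, put
$$\varepsilon_\ell=2^{-\ell}\varepsilon,\qquad P^\ell=\frac34\sum_{k\ge0}4^{-k}q^{\varepsilon_{\ell+k}} .$$
Each $P^\ell(y)$ is a probability vector. Coordinatewise, for every $a\in[0,1]^V$,
$$P^\ell(y)\le4^\ell P^0(y),\qquad e^{-\varepsilon_\ell}P^\ell(y)\le P^\ell(y-a)\le e^{\varepsilon_\ell}P^\ell(y).\tag{8}$$

Let $x^S$ be the indegree vector after all edges with tail in $S$ are deleted. In (6), use
$$Q^S=P^\ell(x^S)\qquad\text{when }|S|\in\{2\ell+1,\,2\ell+2\}.$$

Fix $w$, put $y=x^{\{w\}}$, and consider a sequence of length $m\ge2$ starting at $w$. For $i\in\{2\ell+1,2\ell+2\}$, repeated use of (8) gives
$$Q^{S_i}\le e^{(2\ell+1)\varepsilon_\ell}P^\ell(y)\le2P^\ell(y).$$
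In the matrix defining $\mathcal D(\mathbf v)$, subtract from each even column the column before it. By (8), the entries in the row of a vertex $u$ are now bounded in absolute value by
$$2P^\ell_u(y)\ \text{ in column }2\ell+1,\qquad 2\varepsilon_\ell\cdot2P^\ell_u(y)\ \text{ in column }2\ell+2 .$$

Expand the determinant into $m!$ products, apply these bounds, and sum over $v_2,\dots,v_m$. Each factor $P^\ell_{v_a}(y)$ with $a\ge2$ sums to at most $1$. The factor in row $w$ satisfies $P^\ell_w(y)\le2^mP^0_w(y)$, since $2\ell<m$. Hence
$$\sum_{\substack{\mathbf v\text{ of length }m\\ v_1=w}}|\mathcal D(\mathbf v)|\le P^0_w(y)\;m!\,4^m\prod_{\ell=0}^{\lfloor m/2\rfloor-1}2\varepsilon_\ell\le2\varepsilon\,P^0_w(y)\;m!\,4^m\,2^{-\binom{\lfloor m/2\rfloor}{2}} .$$

The series
$$\Gamma=\sum_{m\ge2}m!\,4^m\,2^{-\binom{\lfloor m/2\rfloor}{2}}$$
converges. Take $\varepsilon=1/(2\Gamma)$, which is less than $1/4$. The term $m=1$ in (6) equals $P^0_w(y)$, and the other terms have total absolute value at most $P^0_w(y)$. So, with $x$ the indegree vector of $G$,
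$$0\le p_w\le2P^0_w(y)\le4P^0_w(x).$$
Together with Lemma 9, this shows that $p$ is an impartial mechanism that always selects a vertex. By (7), its loss is at most
$$4\cdot\frac34\sum_{k\ge0}4^{-k}\,\frac{2^k\ln n}{\varepsilon}=\frac{6\ln n}{\varepsilon}.$$
This proves Theorem 3. ∎

## 5. The lower bound

Following Holzman and Moulin [5], symmetrize the mechanism:
$$\bar p_v(G)=\frac1{n!}\sum_\pi p_{\pi(v)}(\pi G),$$
where $\pi$ ranges over the permutations of $V$. Then $\bar p$ is impartial and has total mass at most $k$. It gives equal values to vertices related by an automorphism. It suffices to prove Theorem 4 for $\bar p$, since some relabelling of the resulting graph then works for $p$.

**The graph.** Let $W_0=L_0$ consist of the single vertex $(\emptyset,1)$. For $1\le i\le h$, put
$$K_i=2^{i+1}k\,|W_{i-1}|,$$
$$L_i=\{(B,c):B\subseteq W_{i-1},\ |B|=i,\ 1\le c\le K_i\},\qquad W_i=W_{i-1}\cup L_i .$$
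By induction, $|W_i|\ge i+1$ and all layers are nonempty. Also $|W_i|\le2^{i+2}k\,|W_{i-1}|^{i+1}$, so
$$8k|W_i|\le(8k|W_{i-1}|)^{i+1}.$$
It follows that $|W_h|\le(8k)^{(h+1)!}\le n$.

Let each vertex $(B,c)$ receive an edge from every other vertex of $W_h$ that is not in $B$. Add isolated vertices to obtain a graph $G$ on $n$ vertices. Then $\Delta=|W_h|-1\ge h$, and vertices in $L_i$ have indegree $\Delta-i$. So the vertices with indegree greater than $\Delta-h$ are exactly those of $W_{h-1}$.

**Each vertex of $W_{h-1}$ can make itself symmetric to many others.** Let $u=(B,c)\in L_{i-1}$, where $1\le i\le h$. Obtain $G'$ by adding all missing edges from $u$ to $L_i$. Let $w$ be any of the $K_i$ vertices $(B\cup\{u\},c')$ of $L_i$.

In $G'$, both $u$ and $w$ point to every other vertex of $W_i$. Each receives an edge from every other vertex of $W_h\setminus B$. So the transposition $\varphi=(u\ w)$ is an automorphism of $G'[W_i]$.

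Extend $\varphi$ successively to $L_{i+1},\dots,L_h$ by $\varphi(B',c'')=(\varphi(B'),c'')$, and let it fix the isolated vertices. This preserves the rule defining the edges into these layers. All edges from these layers into $W_i$ are present. Hence $\varphi$ is an automorphism of $G'$.

By impartiality and symmetry, $\bar p_u(G)=\bar p_u(G')\le k/K_i$. Therefore
$$\sum_{u\in W_{h-1}}\bar p_u(G)\le\sum_{i=1}^h\frac{k\,|L_{i-1}|}{K_i}\le\sum_{i=1}^h2^{-i-1}<\frac12 .$$
This proves Theorem 4. ∎

## 6. What remains open

The optimal randomized loss for plurality is $\Theta(1)$. For approval it is unbounded, and lies between $\Omega(\log\log n/\log\log\log n)$ and $O(\log n)$. The optimal deterministic loss for plurality is $n^{o(1)}$, but we do not know whether it is bounded. The exact trade-off for correspondences asked for in [4] also remains open.
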